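\documentclass[a4paper, 10pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\title{A note on Cartan subalgebras for lattices in semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Un}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
We show that the von Neumann algebra of $SL_{n}(\Z)$, $n\geqslant 3$, has no Cartan subalgebra. The same holds for every lattice in a connected semisimple Lie group with trivial centre and no compact factor, and the crossed products by free ergodic compact actions of these lattices have a unique Cartan subalgebra up to unitary conjugacy.
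\end{abstract}

\maketitle

\section{Introduction}

Weak amenability owes much of its importance to its consequences for von Neumann algebras. N.~Ozawa and S.~Popa showed in \cite{OP} that if a group $\Gamma$ has Cowling-Haagerup constant $1$, then the normalizer of any amenable subalgebra of $L(\Gamma)$ acts on it in a \emph{weakly compact} way, and this was extended to all weakly amenable groups in \cite{Oz}. Together with free entropy \cite{Vo}, this is the main tool for proving that a II$_{1}$ factor has no Cartan subalgebra, and it is a reason to look for permanence results like those of \cite{RX} and \cite{Fr}. It applies in particular to lattices in simple Lie groups of rank one (see \cite{PV}). Lattices in simple Lie groups of higher rank are not weakly amenable \cite{Ha2}, and whether $L(SL_{n}(\Z))$ has a Cartan subalgebra for $n\geqslant 3$ is a well-known problem (see \cite{Io2}). To our knowledge, the closest result is due to R.~Boutonnet, A.~Ioana and J.~Peterson \cite{BIP}, who ruled out \emph{weakly compact} Cartan subalgebras. The rigidity theorem recently announced in \cite{OA} concerns a different question, that of finite correspondences between group factors, and is not used here.

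We solve this problem, for lattices of any rank, by proving that regular amenable subalgebras are automatically weakly compact (Theorems \ref{thm:lattices} and \ref{thm:weakcompactness}). Weak amenability is replaced by a form of the rapid decay property of \cite{Ha1} and \cite{Jo}. Rapid decay itself fails for $SL_{n}(\Z)$ when $n\geqslant 3$, but we only need it for elements in generic position with respect to a random walk, and this holds in every lattice for elementary reasons. The same proof gives the uniqueness of the Cartan subalgebra for compact actions. It does not cover arbitrary actions, and in particular leaves open the question of \cite{Po} about $SL_{n}(\Z)\curvearrowright\mathbb{T}^{n}$.

The main difficulty is that rapid decay is a statement about finitely supported elements, while nothing is known about the Fourier coefficients of a normalizing unitary. We approximate each letter of a long random word separately. The errors are then too large to be summed, but the spectral theorem shows that the correlation with the true word decays at an arbitrarily small exponential rate. This use of spectral radii goes back to H.~Kesten \cite{Ke}, and playing a small exponential loss against a fixed exponential gain is in the spirit of V.~Lafforgue's strong property (T) \cite{La}. The geometric part of the proof is a quantitative relative of the arguments on flag manifolds used for C*-simplicity in \cite{BCH}.

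\section{Definitions and notations}

Let $(M, \tau)$ be a von Neumann algebra with a faithful normal tracial state and set $\|x\|_{2} = \tau(x^{*}x)^{1/2}$. For a von Neumann subalgebra $A\subset M$, we write $E_{A}$ for the $\tau$-preserving conditional expectation, $\Un(A)$ for the unitary group and $\N_{M}(A) = \{v\in \Un(M) : vAv^{*} = A\}$ for the normalizer. The subalgebra is \emph{regular} if $\N_{M}(A)'' = M$, and it is a \emph{Cartan subalgebra} if it is moreover maximal abelian. For $a\in \Un(A)$, we denote by $p_{a}$ the orthogonal projection of $L^{2}(A)$ onto $\mathbb{C}a$. The Hilbert-Schmidt norm is written $\|\cdot\|_{\HS}$. All our random variables take finitely many values, and $\E$ is their expectation.

We will use two standard consequences of the amenability of $A$ (see \cite{Co}). First, $A$ is injective, so that $E_{A}$ extends to a unital completely positive map $\Psi : \B(L^{2}(M))\rightarrow A$, which is automatically $A$-bimodular. Second, for finite families $(a_{i})$ and $(b_{i})$ in $A$,
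\begin{equation}\label{eq:amenable}
\Big|\sum_{i}\tau(a_{i}b_{i}^{*})\Big| \leqslant \Big\|\sum_{i}a_{i}\otimes \overline{b_{i}}\Big\|_{A\otimes_{\min}\overline{A}}.
\end{equation}

Throughout, $\Gamma$ is a finitely generated group, $B_{L}$ is the ball of radius $L$ for a fixed word length and $\lambda$ is the left regular representation. Let $\Gamma\curvearrowright X$ be an ergodic probability measure preserving action which is \emph{compact}, meaning that the finite-dimensional invariant subspaces span a dense subspace of $L^{2}(X)$. Set $M = L^{\infty}(X)\rtimes \Gamma$, with canonical unitaries $(u_{g})_{g\in \Gamma}$. We allow $X$ to be a point, in which case $M = L(\Gamma)$. For $V\subset \Gamma$, let $P_{V}$ be the projection of $L^{2}(M)$ onto the closed span of the spaces $L^{\infty}(X)u_{h}$, $h\in V$.

If $W\subset L^{2}(X)$ is a finite-dimensional invariant subspace with orthonormal basis $(\beta_{j})$, then $\sum_{j}|\beta_{j}|^{2}$ is an invariant function. It is therefore constant, so that
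\begin{equation}\label{eq:basis}
\|\beta_{j}\|_{\infty}^{2}\leqslant \dim W.
\end{equation}
Call $W$ \emph{admissible} if it also contains $1$ and is stable under complex conjugation. The span $W^{L}$ of the products of $L$ elements of $W$ is then admissible, of dimension at most $(1+L)^{\dim W}$. We set
\begin{equation*}
M_{L}(W) = \mathrm{span}\{\beta u_{h} : \beta\in W^{L},\ h\in B_{L}\}.
\end{equation*}
These spaces are self-adjoint and satisfy $M_{L}(W)M_{L'}(W)\subset M_{L+L'}(W)$. Their union over all $L$ and $W$ is a weakly dense $*$-subalgebra of $M$.

\section{Preliminaries}

An inclusion $A\subset M$ is \emph{weakly compact} if there is a state on $\B(L^{2}(A))$ which restricts to $\tau$ on $A$ and which is invariant under conjugation by $\Un(A)$ and by the unitaries $a\mapsto t^{*}at$, $t\in \N_{M}(A)$. This is one of the equivalent conditions of \cite[Prop 3.2]{OP}. We will check it by means of a spectral criterion.

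Let $F\subset \N_{M}(A)$ be a finite set with $1\in F = F^{*}$. Choose $t$ uniformly in $F$, and then $t'$ uniformly in $F\cap t\,\Un(A)$. We call $(t, t')$ a \emph{random $F$-pair}. Conditionally on their common class in the group $\N_{M}(A)/\Un(A)$, the variables $t$ and $t'$ are independent and have the same law. Moreover, $(t^{*}, t'^{*})$ has the same law as $(t, t')$. The formula
\begin{equation*}
\pi(t, t')a = t'^{*}at = (t'^{*}t)(t^{*}at)
\end{equation*}
defines a unitary operator on $L^{2}(A)$, whose adjoint is $\pi(t^{*}, t'^{*})$. Hence
\begin{equation*}
\Theta_{F}(\eta) = \E\,\pi(t, t')\,\eta\,\pi(t, t')^{*}
\end{equation*}
defines a self-adjoint contraction on the space of Hilbert-Schmidt operators on $L^{2}(A)$.

\begin{lemma}\label{lem:criterion}
Let $A$ be a regular subalgebra of a finite factor $M$. If $\|\Theta_{F}\| = 1$ for every $F$ as above, then $A\subset M$ is weakly compact.
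\end{lemma}

\begin{proof}
The pair $(1, 1)$ has positive probability, so $-1$ is not in the spectrum of $\Theta_{F}$. Thus $1$ is in the spectrum, and there are unit vectors $\eta_{n}$ with $\langle \Theta_{F}\eta_{n}, \eta_{n}\rangle\rightarrow 1$. They are asymptotically invariant under conjugation by $\pi(t, t')$ for every pair of positive probability. This includes the operators $\pi(t, t)$ for $t\in F$ and the operators $\pi(1, v^{*}) = v$ for $v\in F\cap \Un(A)$. Take a weak-$*$ cluster point of the states $\Tr(\eta_{n}^{*}\,\cdot\,\eta_{n})$, and then a cluster point as $F$ increases. We get a state $\varphi$ with the required invariance.

It remains to see that $\varphi_{\vert A} = \tau$. The state $\varphi_{\vert A}$ is tracial, so by Dixmier's averaging theorem it is determined by its restriction to the centre $Z$ of $A$. Since $\N_{M}(A)$ generates a factor, it acts ergodically on $Z$. Hence $Z$ is either diffuse, or finite-dimensional with atoms of equal trace. Let $p, q\in Z$ be projections with the same trace. By exhaustion, there are $v_{i}\in \N_{M}(A)$ and a partition of unity $(z_{i})$ in $Z$ refining $(p, 1-p)$ such that $(v_{i}z_{i}v_{i}^{*})$ is a partition of unity and $\sum_{z_{i}\leqslant p}v_{i}z_{i}v_{i}^{*} = q$. Then $\sum_{i}v_{i}z_{i}$ belongs to $\N_{M}(A)$ and conjugates $p$ to $q$. So $\varphi(p)$ only depends on $\tau(p)$. By additivity and positivity, $\varphi(p) = \tau(p)$, and therefore $\varphi = \tau$ on $Z$.
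\end{proof}

We also need two classical estimates on random matrix products, which go back to Y.~Guivarc'h and E.~Le Page. For lines $p = \R v$ and $q = \R w$ in $\R^{d}$ spanned by unit vectors, and for a unit vector $e$, set $d(p, q) = \min\|v\pm w\|$ and $\delta(p, e) = |\langle v, e\rangle|$. Note that $|\delta(p, e) - \delta(q, e)|\leqslant d(p, q)$.

\begin{theorem}[{see \cite[Chap 14]{BQ}}]\label{thm:random}
Let $\mu$ be a finitely supported symmetric probability measure on $GL_{d}(\R)$ whose support generates a strongly irreducible and proximal group. For every small enough $c_{0} > 0$, there are $c, C > 0$ such that for all $\ell\geqslant 1$, all lines $p, q$ and all unit vectors $e$,
\begin{equation*}
\mu^{*\ell}\{g : d(gp, gq) > \exp(-c_{0}\ell)\}\leqslant C\exp(-c\ell) \quad\text{and}\quad \mu^{*\ell}\{g : \delta(gp, e) < 2\exp(-c_{0}\ell)\}\leqslant C\exp(-c\ell).
\end{equation*}
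\end{theorem}

Recall that $\Gamma$ has the rapid decay property if $\|\lambda(f)\|\leqslant C(1+L)^{C}\|f\|_{2}$ for some $C$ and all $f$ supported in $B_{L}$. The estimates above suggest the following weakening.

\begin{definition}\label{de:generic}
The group $\Gamma$ has \emph{generic rapid decay} if there are a finitely supported symmetric probability measure $\mu$ on $\Gamma$, constants $c, C > 0$ and subsets $\Sigma_{\ell, g}, V_{\ell, g}\subset \Gamma$, indexed by $\ell\geqslant 1$ and $g\in \Gamma$, with the following properties.
\begin{enumerate}
\item[(i)] For all $\ell$ and all $h\in \Gamma$,
\begin{equation*}
\mu^{*\ell}\{g : h\notin \Sigma_{\ell, g}\}\leqslant Ce^{-c\ell} \quad\text{and}\quad \mu^{*\ell}\{g : gh\notin V_{\ell, g}\}\leqslant Ce^{-c\ell}.
\end{equation*}
\item[(ii)] For all $\ell$, $g$, $L$ and every function $f$ supported in $\Sigma_{\ell, g}\cap B_{L}$,
\begin{equation*}
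\|1_{V_{\ell, g}}\lambda(f)\|_{\B(\ell^{2}(\Gamma))}\leqslant Ce^{C\ell}(1+L)^{C}\|f\|_{2}.
\end{equation*}
\end{enumerate}
\end{definition}

Rapid decay is the case $\Sigma_{\ell, g} = V_{\ell, g} = \Gamma$. What matters in (ii) is that the bound is polynomial in $L$. The exponential loss in $\ell$ will be harmless.

\section{Cartan subalgebras in the von Neumann algebras of lattices}

From now on, $G$ is a nontrivial connected semisimple real Lie group with trivial centre and no compact factor. A lattice $\Gamma$ in $G$ is finitely generated, and it is Zariski dense by Borel's density theorem. In particular its nontrivial conjugacy classes are infinite, so that $L(\Gamma)$ is a factor. We rely on the following result from \cite{BIP}, for which the definition of properly proximal groups will not be needed.

\begin{theorem}[Boutonnet, Ioana, Peterson \cite{BIP}]\label{thm:BIP}
Lattices in $G$ are properly proximal. If $\Gamma$ is properly proximal, then $L(\Gamma)$ has no diffuse regular weakly compact subalgebra. Moreover, for any free ergodic probability measure preserving action $\Gamma\curvearrowright X$, every weakly compact Cartan subalgebra of $L^{\infty}(X)\rtimes \Gamma$ is unitarily conjugate to $L^{\infty}(X)$.
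\end{theorem}

Our main result removes the assumption of weak compactness.

\begin{theorem}\label{thm:lattices}
Let $\Gamma$ be a lattice in $G$.
\begin{enumerate}
\item The factor $L(\Gamma)$ has no diffuse regular amenable subalgebra. In particular, it has no Cartan subalgebra.
\item For every free ergodic compact action $\Gamma\curvearrowright X$, the algebra $L^{\infty}(X)$ is the only Cartan subalgebra of $L^{\infty}(X)\rtimes \Gamma$ up to unitary conjugacy.
\end{enumerate}
\end{theorem}

It will be deduced from a general statement.

\begin{theorem}\label{thm:weakcompactness}
Let $\Gamma$ be a group with generic rapid decay and let $\Gamma\curvearrowright X$ be an ergodic compact action, possibly on a point, such that $M = L^{\infty}(X)\rtimes \Gamma$ is a factor. Then every regular amenable subalgebra of $M$ is weakly compact.
\end{theorem}

The proofs occupy four lemmata. All the geometry is in the first one. Its content is that the elements which are transverse to a given flag, and move another given flag close to it, lie near a single flat of the symmetric space.

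\begin{lemma}\label{lem:geometry}
Every finitely generated, discrete and Zariski dense subgroup $\Gamma$ of $G$ has generic rapid decay.
\end{lemma}

\begin{proof}
Fix an Iwasawa decomposition $G = K\exp(\mathfrak{a})U$, with Cartan involution $\theta$, and set $g^{T} = \theta(g)^{-1}$. We use the following standard facts (see \cite[Chap 6]{BQ}). There are irreducible representations of $G$ on Euclidean spaces $\R^{d_{i}}$, $1\leqslant i\leqslant \dim\mathfrak{a}$, in which $g^{T}$ acts as the transpose of $g$, and unit vectors $v_{i}\in \R^{d_{i}}$ which are fixed by $U$ and satisfy $zv_{i} = \chi_{i}(z)v_{i}$ for $z\in \exp(\mathfrak{a})$. The forms $\log\chi_{i}$ are a basis of $\mathfrak{a}^{*}$, the common stabilizer of the lines $p_{i} = \R v_{i}$ is the minimal parabolic subgroup, and Zariski dense subgroups of $G$ are strongly irreducible and proximal on each $\R^{d_{i}}$. For $SL_{n}(\R)$, one should think of the exterior powers of $\R^{n}$. We write $\|g\|_{i}$ for the operator norm on $\R^{d_{i}}$.

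Let $\mu$ be the uniform measure on a finite symmetric generating set of $\Gamma$. Fix $c_{0}$ such that Theorem \ref{thm:random} applies in all these representations, and set $\kappa = e^{-c_{0}\ell}$. For $h\in \Gamma$, choose a unit vector $e_{i}(h)$ with $\|h^{-1}e_{i}(h)\| = \|h^{-1}\|_{i}$. By the singular value decomposition,
\begin{equation}\label{eq:singular}
\|h^{-1}w\|\geqslant \|h^{-1}\|_{i}\,|\langle w, e_{i}(h)\rangle| \qquad (w\in \R^{d_{i}}).
\end{equation}
We define
\begin{equation*}
\Sigma_{\ell, g} = \{h\in \Gamma : \delta(gp_{i}, e_{i}(h))\geqslant 2\kappa \text{ for all } i\}, \qquad V_{\ell, g} = \{h\in \Gamma : d(hp_{i}, gp_{i})\leqslant \kappa \text{ for all } i\}.
\end{equation*}
Condition (i) of Definition \ref{de:generic} follows from Theorem \ref{thm:random}, applied with $p = p_{i}$, $q = hp_{i}$ and $e = e_{i}(h)$.

To prove (ii), we bound uniformly in $s\in \Gamma$ the cardinality of
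\begin{equation*}
H_{s} = \{h\in \Sigma_{\ell, g}\cap B_{L} : hs\in V_{\ell, g}\}.
\end{equation*}
Below, $C$ denotes various constants independent of $\ell$, $g$, $L$ and $s$. Choose $k\in K$ with $s\in k\exp(\mathfrak{a})U$, so that $sp_{i} = kp_{i}$ for all $i$. If $h\in H_{s}$, then $\delta(hkp_{i}, e_{i}(h))\geqslant \kappa$. Applying \eqref{eq:singular} to $w = hkv_{i}$ gives
\begin{equation*}
\|h^{-1}\|_{i}\,\|hkv_{i}\|\leqslant \kappa^{-1}.
\end{equation*}
Write $(hk)^{-1} = znk'$ with $z\in \exp(\mathfrak{a})$, $n\in U$ and $k'\in K$. Then $\|hkv_{i}\| = \chi_{i}(z)^{-1}$ and
\begin{equation*}
\|h^{-1}\|_{i} = \|zn\|_{i}\geqslant \|(zn)^{T}v_{i}\| = \chi_{i}(z)\|n^{T}v_{i}\|.
\end{equation*}
Hence $\|n^{T}v_{i}\|\leqslant \kappa^{-1}$ for all $i$. The unipotent group $U^{T}$ meets the minimal parabolic subgroup trivially, and orbits of unipotent groups in affine varieties are closed (Kostant-Rosenlicht). The orbit map $n^{T}\mapsto (n^{T}v_{i})_{i}$ is thus a closed immersion, and the matrix coefficients of $\Ad(n)^{\pm 1}$ are polynomials in the coordinates of the vectors $n^{T}v_{i}$. (For $SL_{n}(\R)$, the entries of $n$ are themselves among these coordinates.) It follows that $\|\Ad(n)^{\pm 1}\|\leqslant Ce^{C\ell}$.

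On the other hand, $|\log\chi_{i}(z)| = |\log\|hkv_{i}\||\leqslant CL$ for all $i$, because $h\in B_{L}$. So $\log z$ lies in a fixed subset of $\mathfrak{a}$ covered by $C(1+L)^{\dim\mathfrak{a}}$ balls of radius $1$. If $h_{1}, h_{2}\in H_{s}$ are such that $\log z_{1}$ and $\log z_{2}$ lie in the same ball, then
\begin{equation*}
h_{1}h_{2}^{-1} = k_{1}'^{-1}n_{1}^{-1}(z_{1}^{-1}z_{2})n_{2}k_{2}'
\end{equation*}
satisfies $\|\Ad(h_{1}h_{2}^{-1})\|\leqslant Ce^{C\ell}$. Since $\Gamma$ is discrete and the Haar measure of $\{\|\Ad(\cdot)\|\leqslant R\}$ grows polynomially in $R$, at most $Ce^{C\ell}$ elements of $\Gamma$ satisfy such a bound. We have proved that $|H_{s}|\leqslant Ce^{C\ell}(1+L)^{\dim\mathfrak{a}}$.

Finally, let $f$ be supported in $\Sigma_{\ell, g}\cap B_{L}$ and let $\xi\in \ell^{2}(\Gamma)$. By the Cauchy-Schwarz inequality,
\begin{equation*}
\|1_{V_{\ell, g}}\lambda(f)\xi\| \leqslant \sum_{h}|f(h)|\,\|1_{h^{-1}V_{\ell, g}}\xi\| \leqslant \|f\|_{2}\Big(\sum_{s\in \Gamma}|H_{s}|\,|\xi(s)|^{2}\Big)^{1/2},
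\end{equation*}
which gives (ii).
\end{proof}

We now place ourselves in the setting of Theorem \ref{thm:weakcompactness}. We fix $\mu$, $c$, $C$, $\Sigma_{\ell, g}$ and $V_{\ell, g}$ as in Definition \ref{de:generic}, a regular amenable subalgebra $A\subset M$, and an extension $\Psi : \B(L^{2}(M))\rightarrow A$ of $E_{A}$. The state $\Phi = \tau\circ \Psi$ on $\B(L^{2}(M))$ extends $\tau$. The next lemma says that a generic element of small length cannot be correlated with a unitary of $A$ whose law is very spread out.

\begin{lemma}\label{lem:schatten}
Let $W$ be admissible and let $y, z\in M$ be contractions. Let $(x, a)$ be a random variable with values in $P_{\Sigma_{\ell, g}}M_{L}(W)\times \Un(A)$ such that $\|x\|_{2}\leqslant 1$. Then
\begin{equation*}
|\E\,\Phi(yP_{V_{\ell, g}}xza^{*})|\leqslant Ce^{C\ell}(1+L)^{C+\dim W}\,\|\E\,p_{a}\|_{\HS}^{1/2}.
\end{equation*}
\end{lemma}

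\begin{proof}
Write $P = P_{V_{\ell, g}}$ and $\Lambda = Ce^{C\ell}(1+L)^{C+\dim W}$. Let $(\beta_{j})$ be an orthonormal basis of $W^{L}$. The elements $e_{i} = \beta_{j}u_{h}$, where $i = (j, h)$ and $h\in \Sigma_{\ell, g}\cap B_{L}$, form an orthonormal basis of $\mathcal{E} = P_{\Sigma_{\ell, g}}M_{L}(W)$. We claim that for arbitrary operators $Y_{i}$ on a Hilbert space,
\begin{equation}\label{eq:coefficients}
\Big\|\sum_{i}Pe_{i}\otimes Y_{i}\Big\|\leqslant \Lambda\Big(\sum_{i}\|Y_{i}\|^{2}\Big)^{1/2},
\end{equation}
where $Pe_{i}$ is the product of two operators on $L^{2}(M)$. Indeed, set $f(h) = \sum_{j}\|\beta_{j}\|_{\infty}\|Y_{j, h}\|$ and view the operator in \eqref{eq:coefficients} as a block matrix indexed by $\Gamma$. The norms of its blocks are bounded by the entries of $1_{V_{\ell, g}}\lambda(f)$, so that its norm is at most $\|1_{V_{\ell, g}}\lambda(f)\|$. By \eqref{eq:basis}, we have $\|f\|_{2}\leqslant \dim(W^{L})(\sum_{i}\|Y_{i}\|^{2})^{1/2}$, and the claim follows from Definition \ref{de:generic}(ii).

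Define $T : \mathcal{E}\rightarrow L^{2}(A)$ by $T(x) = \Psi(yPxz)$. The map $\Psi(y\,\cdot\,z)$ is completely contractive. Using \eqref{eq:amenable} and then \eqref{eq:coefficients} twice, we get for every scalar matrix $(k_{ii'})$
\begin{equation*}
\Big|\sum_{i, i'}k_{ii'}\,\tau(T(e_{i})T(e_{i'})^{*})\Big| \leqslant \Big\|\sum_{i, i'}k_{ii'}\,Pe_{i}\otimes \overline{Pe_{i'}}\Big\| \leqslant \Lambda^{2}\Big(\sum_{i, i'}|k_{ii'}|^{2}\Big)^{1/2}.
\end{equation*}
In other words, $\|TT^{*}\|_{\HS} = \|T^{*}T\|_{\HS}\leqslant \Lambda^{2}$. Since $\Psi$ is $A$-bimodular, $\Phi(yPxza^{*}) = \tau(T(x)a^{*})$, and this has modulus at most $\|T^{*}a\|_{2}$. To conclude, note that
\begin{equation*}
\E\,\|T^{*}a\|_{2}^{2} = \Tr(TT^{*}\,\E\,p_{a})\leqslant \Lambda^{2}\,\|\E\,p_{a}\|_{\HS}. \qedhere
\end{equation*}
\end{proof}

We next remove the genericity assumption by means of the random walk on $\Gamma$. Suppose that for each $s\in \supp\mu$ we are given a contraction $m_{s}\in M$ which is a finite linear combination of elements of $\N_{M}(A)$, the absolute values of the coefficients summing to at most $N$. Define an operator on $L^{2}(M)$ by
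\begin{equation}\label{eq:Q}
Q\xi = \sum_{s}\mu(s)\,u_{s}\xi m_{s}^{*},
\end{equation}
and let $R_{0}$ be an integer such that $\supp\mu\subset B_{R_{0}}$.

\begin{lemma}\label{lem:upper}
Let $\ell\geqslant 1$ and $\zeta = Q^{\ell}(1)\in M$. Let $(x, a)$ be a random variable with values in $M_{L}(W)\times \Un(A)$ such that $\|x\|_{2}\leqslant 1$. Then
\begin{equation*}
|\E\,\tau(\zeta^{*}x\zeta a^{*})|\leqslant 2\sqrt{C}e^{-c\ell/2} + C(N^{2}e^{C})^{\ell}(1+L+R_{0}\ell)^{C+\dim W}\,\|\E\,p_{a}\|_{\HS}^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $s_{1}, \dots, s_{\ell}$ be independent with law $\mu$, and set $g = s_{1}\cdots s_{\ell}$ and $m = m_{s_{1}}\cdots m_{s_{\ell}}$, so that $\zeta = \E\,u_{g}m^{*}$. Let $(g', m')$ be obtained in the same way from a second word, the two words and $(x, a)$ being independent. Then
\begin{equation*}
\E\,\tau(\zeta^{*}x\zeta a^{*}) = \E\,\tau(u_{g}^{*}x_{0}w), \quad\text{where } x_{0} = xu_{g'} \text{ and } w = m'^{*}a^{*}m.
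\end{equation*}
Here $w$ is a contraction and $x_{0}\in M_{L+R_{0}\ell}(W)$. Let $x_{1}$ be the part of $x_{0}$ supported on $\Sigma_{\ell, g}$ and let $P = P_{V_{\ell, g}}$. Since $\Phi$ extends $\tau$,
\begin{equation}\label{eq:three}
\tau(u_{g}^{*}x_{0}w) = \tau(u_{g}^{*}(x_{0}-x_{1})w) + \Phi(u_{g}^{*}(1-P)x_{1}w) + \Phi(u_{g}^{*}Px_{1}w).
\end{equation}

The first term has modulus at most $\|x_{0}-x_{1}\|_{2}$. As $x_{0}$ is independent of $g$, Definition \ref{de:generic}(i) gives $\E\,\|x_{0}-x_{1}\|_{2}^{2}\leqslant Ce^{-c\ell}$.

For the second term, the Cauchy-Schwarz inequality for $\Phi$ yields
\begin{equation*}
|\Phi(u_{g}^{*}(1-P)x_{1}w)|^{2}\leqslant \Phi(u_{g}^{*}(1-P)u_{g})\,\|x_{1}w\|_{2}^{2}\leqslant \Phi(u_{g}^{*}(1-P)u_{g}).
\end{equation*}
The operator $u_{g}^{*}(1-P)u_{g}$ is the projection associated with the set $\{h : gh\notin V_{\ell, g}\}$. By Definition \ref{de:generic}(i), its expectation has norm at most $Ce^{-c\ell}$. The first two terms of \eqref{eq:three} therefore contribute at most $2\sqrt{C}e^{-c\ell/2}$.

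For the third term, we condition on the two words and expand $m$ and $m'$. This writes $w$ as a linear combination of elements
\begin{equation*}
v'^{*}a^{*}v = (v'^{*}v)(v^{*}av)^{*}, \qquad v, v'\in \N_{M}(A).
\end{equation*}
The unitaries $v, v'$ and the coefficients do not depend on $(x, a)$, and the absolute values of the coefficients sum to at most $N^{2\ell}$. Moreover, $v^{*}av\in \Un(A)$ and $\|\E\,p_{v^{*}av}\|_{\HS} = \|\E\,p_{a}\|_{\HS}$. Lemma \ref{lem:schatten}, applied to $(x_{1}, v^{*}av)$ with $y = u_{g}^{*}$ and $z = v'^{*}v$, gives the second term in the statement.
\end{proof}

The lower bound to be compared with Lemma \ref{lem:upper} is a fact about Hilbert space operators.

\begin{lemma}\label{lem:lower}
Let $S$ and $Q$ be self-adjoint contractions on a Hilbert space, let $\xi$ be a unit vector and let $0 < \alpha, \gamma < 1$. Assume that $\|S\xi-\xi\| < (1-\alpha)/2$ and $\|Q\xi-\xi\| < (1-\gamma)/2$. Then there are infinitely many $\ell$ such that
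\begin{equation*}
\|S^{r}Q^{\ell}\xi\|\geqslant \alpha^{r}\gamma^{\ell} \quad\text{for all } r\geqslant 0.
\end{equation*}
\end{lemma}

\begin{proof}
Consider the spectral projections $\Pi = 1_{(\alpha, 1]}(S)$ and $\Pi' = 1_{(\gamma, 1]}(Q)$. The assumptions give $\|\Pi\xi-\xi\| < 1/2$ and $\|\Pi'\xi-\xi\| < 1/2$, so that $\langle \Pi\xi, \Pi'\xi\rangle\neq 0$. The complex measure $\nu(E) = \langle \Pi\xi, 1_{E}(Q)\xi\rangle$ on $[-1, 1]$ therefore does not vanish on $(\gamma, 1]$. Its moments are $\nu_{\ell} = \langle \Pi\xi, Q^{\ell}\xi\rangle$. If we had $|\nu_{\ell}| < \gamma^{\ell}$ for all large $\ell$, then the Cauchy transform $\sum_{\ell}\nu_{\ell}z^{-\ell-1}$ of $\nu$ would extend holomorphically to $\{|z| > \gamma\}$, and $\nu$ would vanish on $(\gamma, 1]$ by the Stieltjes inversion formula. Hence $|\nu_{\ell}|\geqslant \gamma^{\ell}$ for infinitely many $\ell$. For these values,
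\begin{equation*}
\|S^{r}Q^{\ell}\xi\|\geqslant \alpha^{r}\|\Pi Q^{\ell}\xi\|\geqslant \alpha^{r}|\nu_{\ell}|\geqslant \alpha^{r}\gamma^{\ell}. \qedhere
\end{equation*}
\end{proof}

We can now put the two bounds together. The order of the choices is essential: the generators of $\Gamma$ are first approximated by the normalizer, then the ratio of the lengths of the two random walks is fixed, and only then is the normalizer approximated by finitely supported elements.

\begin{proof}[Proof of Theorem \ref{thm:weakcompactness}]
Suppose that $A\subset M$ is not weakly compact. By Lemma \ref{lem:criterion}, there is a finite set $F\subset \N_{M}(A)$ with $1\in F = F^{*}$ and $\rho = \|\Theta_{F}\| < 1$.

Set $\gamma = e^{-c/16}$. Since $A$ is regular, the span of $\N_{M}(A)$ is a weakly dense $*$-subalgebra of $M$. By Kaplansky's density theorem, it contains contractions $m_{s}$, $s\in \supp\mu$, with $\|m_{s}-u_{s}\|_{2} < (1-\gamma)/2$ and $m_{s^{-1}} = m_{s}^{*}$. The operator $Q$ of \eqref{eq:Q} is then a self-adjoint contraction, and $\|Q(1)-1\|_{2} < (1-\gamma)/2$. This choice determines a constant $N$. We fix an integer $D\geqslant 1$ such that
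\begin{equation}\label{eq:D}
N^{2}e^{C}\rho^{D/2}\leqslant e^{-c}.
\end{equation}
Set $\alpha = e^{-c/(16D)}$. By Kaplansky's theorem again, there are an admissible space $W$, an integer $R$ and contractions $b_{t}\in M_{R}(W)$, $t\in F$, with $\|b_{t}-t\|_{2} < (1-\alpha)/2$ and $b_{t^{*}} = b_{t}^{*}$. The operator
\begin{equation*}
S\xi = \frac{1}{|F|}\sum_{t\in F}b_{t}\xi t^{*}
\end{equation*}
is a self-adjoint contraction on $L^{2}(M)$, and $\|S(1)-1\|_{2} < (1-\alpha)/2$. For $\ell\geqslant 1$, write $r = D\ell$ and $\zeta = Q^{\ell}(1)$. By Lemma \ref{lem:lower},
\begin{equation}\label{eq:lower}
\|S^{r}\zeta\|_{2}^{2}\geqslant \alpha^{2r}\gamma^{2\ell} = e^{-c\ell/4} \quad\text{for infinitely many } \ell.
\end{equation}

Let $(t_{1}, t_{1}'), \dots, (t_{r}, t_{r}')$ be independent random $F$-pairs, and set
\begin{equation*}
v = t_{1}\cdots t_{r}, \qquad v' = t_{1}'\cdots t_{r}', \qquad b = b_{t_{1}}\cdots b_{t_{r}}, \qquad b' = b_{t_{1}'}\cdots b_{t_{r}'}.
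\end{equation*}
The element $x = b'^{*}b$ is a contraction in $M_{2Rr}(W)$. The element $a = v'^{*}v = \pi(t_{r}, t_{r}')\cdots\pi(t_{1}, t_{1}')1$ belongs to $\Un(A)$, and
\begin{equation}\label{eq:gap}
\|\E\,p_{a}\|_{\HS} = \|\Theta_{F}^{r}(p_{1})\|_{\HS}\leqslant \rho^{r}.
\end{equation}
We have $S^{r}\zeta = \E\,b\zeta v^{*}$. Let $\mathcal{F}$ be the $\sigma$-algebra generated by the classes of $t_{1}, \dots, t_{r}$ modulo $\Un(A)$. Conditionally on $\mathcal{F}$, the pairs $(b, v)$ and $(b', v')$ are independent and have the same law. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\|S^{r}\zeta\|_{2}^{2}\leqslant \E\,\big\|\E(b\zeta v^{*}\mid \mathcal{F})\big\|_{2}^{2} = \E\,\tau\big((b'\zeta v'^{*})^{*}b\zeta v^{*}\big) = \E\,\tau(\zeta^{*}x\zeta a^{*}).
\end{equation}
Lemma \ref{lem:upper}, together with \eqref{eq:D} and \eqref{eq:gap}, now gives for every $\ell$
\begin{equation*}
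\|S^{r}\zeta\|_{2}^{2}\leqslant 2\sqrt{C}e^{-c\ell/2} + C\big(1+(2RD+R_{0})\ell\big)^{C+\dim W}e^{-c\ell}.
\end{equation*}
Since $R$, $D$ and $W$ do not depend on $\ell$, this contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattices}]
By Lemma \ref{lem:geometry}, the lattice $\Gamma$ has generic rapid decay. Both $L(\Gamma)$ and the crossed product by a free ergodic action are factors. By Theorem \ref{thm:weakcompactness}, the regular amenable subalgebras of the algebras in the statement, and in particular their Cartan subalgebras, are weakly compact. The two assertions then follow from Theorem \ref{thm:BIP}.
\end{proof}

\begin{example}
For every $n\geqslant 3$, the factor $L(PSL_{n}(\Z))$ has no Cartan subalgebra, so it is not isomorphic to the crossed product of any free ergodic probability measure preserving action. It is a direct summand of $L(SL_{n}(\Z))$, which therefore has no Cartan subalgebra either. Regularity cannot be dropped from Theorem \ref{thm:weakcompactness} in this case. Indeed, $SL_{3}(\Z)$ contains $\Z^{2}\rtimes SL_{2}(\Z)$, and the action of $SL_{2}(\Z)$ on $L(\Z^{2})$ is not weakly compact (see \cite{Oz}).
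\end{example}

\begin{example}
The translation action $SL_{3}(\Z)\curvearrowright SL_{3}(\Z_{p})$ is free, ergodic and profinite, hence compact. By Theorem \ref{thm:lattices}, any free ergodic probability measure preserving action of a countable group with an isomorphic crossed product is orbit equivalent to it. By A.~Ioana's superrigidity theorem \cite{Io1}, the two actions are then virtually conjugate. The same applies to every free ergodic profinite action of a lattice in $G$ with property (T).
\end{example}

\begin{example}
By Theorems \ref{thm:BIP} and \ref{thm:weakcompactness}, $L(\Gamma)$ has no Cartan subalgebra whenever $\Gamma$ has infinite conjugacy classes, is properly proximal and has the rapid decay property. The last two properties hold for the $\widetilde{A}_{2}$-groups of \cite{RRS}, linear or not, and for the mapping class groups of closed orientable surfaces of genus at least $3$ (see \cite{RRS}, \cite{BM} and \cite{HHL}).
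\end{example}

\begin{example}
Let $\widehat{\mathbb{G}}$ be a unimodular discrete quantum group with the rapid decay property \cite{Ve}, and assume that $M = L^{\infty}(\mathbb{G})$ is a factor. Then every Cartan subalgebra $A\subset M$ is weakly compact, with no assumption of weak amenability. To see this, let $M_{L}$ be the span of the coefficients of the representations of length at most $L$, so that $\|x\|\leqslant \Lambda_{L}\|x\|_{2}$ on $M_{L}$ with $\Lambda_{L}$ polynomial in $L$. Let $(e_{i})$ be an orthonormal basis of $M_{L}$. For each character $\chi$ of $A$, the functional $\chi\circ E_{A}$ is a state, so that $\sum_{i}|\chi(E_{A}(e_{i}))|^{2}\leqslant \Lambda_{L}^{2}$. The restriction of $E_{A}$ to $M_{L}$ thus has Hilbert-Schmidt norm at most $\Lambda_{L}$. Suppose that $\rho = \|\Theta_{F}\| < 1$, choose $\alpha < 1$ with $\alpha^{4} > \rho$, and define $S$, $x$ and $a$ as in the proof of Theorem \ref{thm:weakcompactness}, with $b_{t}\in M_{R}$. The spectral theorem, \eqref{eq:jensen} with $\zeta = 1$, the last step of the proof of Lemma \ref{lem:schatten} and \eqref{eq:gap} give
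\begin{equation*}
\alpha^{2r}/4\leqslant \|S^{r}(1)\|_{2}^{2}\leqslant \E\,\tau(E_{A}(x)a^{*})\leqslant \Lambda_{2Rr}\,\rho^{r/2}
\end{equation*}
for all $r$, which is impossible. Lemma \ref{lem:criterion} therefore applies.
\end{example}

\begin{thebibliography}{99}

\bibitem{BM}
J.~Behrstock and Y.~Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. Lond. Math. Soc. \textbf{84} (2011), 765--784.

\bibitem{BCH}
M.~Bekka, M.~Cowling and P.~de la Harpe, \emph{Some groups whose reduced C*-algebra is simple}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{80} (1994), 117--134.

\bibitem{BQ}
Y.~Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Ergeb. Math. Grenzgeb. (3), vol.~62, Springer, 2016.

\bibitem{BIP}
R.~Boutonnet, A.~Ioana and J.~Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 445--482.

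\bibitem{Co}
A.~Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{Fr}
A.~Freslon, \emph{A note on weak amenability for free products of discrete quantum groups}, arXiv:1111.5168 (2011).

\bibitem{Ha1}
U.~Haagerup, \emph{An example of a non nuclear C*-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem{Ha2}
U.~Haagerup, \emph{Group C*-algebras without the completely bounded approximation property}, J. Lie Theory \textbf{26} (2016), 861--887.

\bibitem{HHL}
C.~Horbez, J.~Huang and J.~L\'ecureux, \emph{Proper proximality in non-positive curvature}, Amer. J. Math. \textbf{145} (2023), 1327--1364.

\bibitem{Io1}
A.~Ioana, \emph{Cocycle superrigidity for profinite actions of property (T) groups}, Duke Math. J. \textbf{157} (2011), 337--367.

\bibitem{Io2}
A.~Ioana, \emph{Rigidity for von Neumann algebras}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

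\bibitem{Jo}
P.~Jolissaint, \emph{Rapidly decreasing functions in reduced C*-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990), 167--196.

\bibitem{Ke}
H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959), 336--354.

\bibitem{La}
V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.

\bibitem{OA}
OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Oz}
N.~Ozawa, \emph{Examples of groups which are not weakly amenable}, Kyoto J. Math. \textbf{52} (2012), 333--344.

\bibitem{OP}
N.~Ozawa and S.~Popa, \emph{On a class of II$_{1}$ factors with at most one Cartan subalgebra}, Ann. of Math. \textbf{172} (2010), 713--749.

\bibitem{Po}
S.~Popa, \emph{Some open problems in W*-rigidity}, problem list, Paris, June 2013.

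\bibitem{PV}
S.~Popa and S.~Vaes, \emph{Unique Cartan decomposition for II$_{1}$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. \textbf{694} (2014), 215--239.

\bibitem{RRS}
J.~Ramagge, G.~Robertson and T.~Steger, \emph{A Haagerup inequality for $\widetilde{A}_{1}\times\widetilde{A}_{1}$ and $\widetilde{A}_{2}$ buildings}, Geom. Funct. Anal. \textbf{8} (1998), 702--731.

\bibitem{RX}
E.~Ricard and Q.~Xu, \emph{Khintchine type inequalities for reduced free products and applications}, J. Reine Angew. Math. \textbf{599} (2006), 27--59.

\bibitem{Ve}
R.~Vergnioux, \emph{The property of rapid decay for discrete quantum groups}, J. Operator Theory \textbf{57} (2007), 303--324.

\bibitem{Vo}
D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras}, Geom. Funct. Anal. \textbf{6} (1996), 172--199.

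\end{thebibliography}

\end{document}
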